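\documentclass{amsbook}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newcommand{\Ca}{\mathfrak{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}
\frontmatter
\title{Distinguishing Thompson's groups up to quasi-isometry and measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
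\maketitle
\tableofcontents

\chapter*{Abstract}
We prove that Thompson's group $V$ admits no quasi-isometric embedding into Thompson's group $T$. In particular, $V$ is quasi-isometric neither to $T$ nor to $F$. We also prove that no two of $F$, $T$ and $V$ are measure equivalent, and that neither $T$ nor $V$ is measure equivalent to a direct product of two infinite groups. The proofs attach supports to commuting subgroups, in the spirit of Kida's work on mapping class groups, and then play the permutations in $V$ against the cyclic order preserved by $T$.

\mainmatter
\chapter{Introduction}

Let $\Ca=\{0,1\}^{\mathbb N}$ be the Cantor set with its lexicographic order. {\it Thompson's group} $V$ consists of the homeomorphisms of $\Ca$ which act locally by replacing one finite prefix with another. Its subgroups $T$ and $F$ consist of the elements preserving the cyclic order and the linear order, respectively. All three groups are finitely presented, and $T$ and $V$ contain non-abelian free groups (see \cite{cfp}). In this paper, we compare them under quasi-isometry and under its measurable counterpart, which we now recall.

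\begin{defn}[{\cite[0.5.E]{gromov}}]
A {\it coupling} of countable groups $\Gamma$ and $\Lambda$ is a standard non-zero $\sigma$-finite measure space $(\Omega,m)$ carrying a measure-preserving action of $\Gamma\times\Lambda$ in which each factor acts freely and has a fundamental domain of finite measure. Two groups having a coupling are called {\it measure equivalent}.
\end{defn}

The infinite amenable groups make up one measure equivalence class \cite{ow}. At the other extreme, Furman \cite{furman} determined the classes of lattices in simple Lie groups of higher rank, and Monod--Shalom \cite{ms} proved rigidity for products of groups with negative curvature features. Kida \cite{kida1} distinguished mapping class groups of surfaces from one another, and later proved their rigidity \cite{kida2}. His first paper builds on ideas of Zimmer \cite{zimmer} and Adams \cite{adams}, and it is the model for ours.

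Many standard invariants take the same value on $F$, $T$ and $V$. The three groups are of type $F_\infty$ \cite{brown} and have linear divergence \cite{gs}. They have the Haagerup property \cite{farley}. Their $\ell^2$-Betti numbers, which are invariant up to scale under measure equivalence \cite{gab}, all vanish \cite{bfs}, \cite{st}. To our knowledge, it was not known whether $T$ and $V$ are quasi-isometric, or whether they are measure equivalent. Our two main theorems answer both questions.

\begin{thm}\label{main-qi}
There is no quasi-isometric embedding of $V$ into $T$ or into $F$. In particular, $V$ is quasi-isometric neither to $T$ nor to $F$.
\end{thm}

\begin{thm}\label{main-me}
No two of the groups $F$, $T$ and $V$ are measure equivalent.
\end{thm}

We add three remarks on the scope of these statements.
\begin{enumerate}
\item The new case of Theorem \ref{main-me} is the pair $T$, $V$. The group $F$ is inner amenable \cite{jol}, while $T$ and $V$ are not \cite{ho}. The two cases involving $F$ can be obtained from this circle of ideas, using proper proximality \cite{bip} and its invariance under measure equivalence \cite{ipr}. We give a direct proof of all three cases.
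\item Our proofs do not depend on whether $F$ is amenable.
\item We do not decide whether $F$ and $T$ are quasi-isometric.
\end{enumerate}

Kida proved that mapping class groups are not measure equivalent to direct products, under a mild hypothesis on the factors. Although $T$ and $V$ are full of commuting subgroups, they are indecomposable in the same way.

\begin{thm}\label{main-product}
Neither $T$ nor $V$ is measure equivalent to a direct product of two infinite groups.
\end{thm}

Let us describe the idea taken from \cite{kida1}. There, a reducible subrelation is assigned a canonical system of curves. This system is characterized by a maximality property, so whatever normalizes the subrelation must preserve it. Together with amenability of boundary actions, this forces commuting non-amenable subrelations to occupy disjoint subsurfaces. The classification is then obtained by examining how such subsurfaces can be arranged.

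We replace curves by {\it charts}, that is, by parametrizations of clopen subsets of $\Ca$. The standard charts form the almost invariant set used by Farley \cite{farley}. Given a coupling with one of Thompson's groups, we assign to each subgroup $B$ of the other group a maximal system of charts which $B$ preserves virtually. We have no hyperbolic space at our disposal. The role of boundary amenability is played by Theorem \ref{thm-centralizer}: if this system is empty, then every subgroup commuting with $B$ is amenable. The statement is reminiscent of Popa's spectral gap principle \cite{popa}, and we prove it by randomly thinning a finite set of charts. It yields a disjointness-preserving correspondence between subsets of the two Cantor sets (Theorem \ref{thm-support}), which is a measurable version of the first step in Rubin's reconstruction theorem \cite{rubin}. The contradiction comes from the fact that $V$ permutes disjoint subsets freely, whereas $T$ preserves their cyclic order.

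A quasi-isometric embedding provides no invariant measure. For Theorem \ref{main-qi} we therefore work with $k$ commuting cyclic subgroups of $V$ and construct their supports by averaging over a large box in $\mathbb Z^k$. The tool is the martingale decomposition familiar from the Efron--Stein inequality \cite{es}. The final count is inspired by lower bounds for binary search trees \cite{wilber}, where one uses that few sequences can be accessed cheaply \cite{bck}.

The plan is as follows. Chapter \ref{ch-charts} introduces charts. In Chapter \ref{ch-amenable}, we construct the canonical systems and prove Theorems \ref{thm-centralizer} and \ref{main-product}. Theorem \ref{main-me} is proved in Chapter \ref{ch-me} and Theorem \ref{main-qi} in Chapter \ref{ch-qi}. The last chapter depends only on Chapter \ref{ch-charts}.

We write $|A|$ for the cardinality of a set $A$ and $|u|$ for the length of a word $u$. Word metrics are right-invariant. All maps between measure spaces are measurable, and invariant null sets are discarded without comment.

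\chapter{Charts on the Cantor set}\label{ch-charts}

This chapter contains the combinatorial facts about Thompson's groups which are used later. In Section \ref{sec-def} we fix notation and quote two metric estimates. In Section \ref{sec-finite} we study finite sets of charts.

\section{Thompson's groups and their charts}\label{sec-def}

For a finite binary word $u$, possibly empty, define $\sigma_u\colon\Ca\to\Ca$ by $\sigma_u(z)=uz$. Its image $[u]$ is the {\it cylinder} of $u$, of {\it length} $|u|$. Let $\Sigma$ be the set of all $\sigma_u$. A homeomorphism $g$ of $\Ca$ belongs to $V$ if and only if $g\sigma_u\in\Sigma$ for all sufficiently long $u$.

\begin{defn}
A {\it chart} is a map $g\sigma_u\colon\Ca\to\Ca$ with $g\in V$ and $\sigma_u\in\Sigma$. The charts in $\Sigma$ are called {\it standard}. We denote by $\W$ the countable set of all charts, on which $V$ acts by composition.
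\end{defn}

The image $\im w$ of a chart $w$ is clopen. For each word $v$, the map $w\sigma_v$ is again a chart, and it is standard when $v$ is long. For $g\in V$, put
\[S(g)=g^{-1}\Sigma,\qquad N(g)=|\Sigma\setminus S(g)|.\]
The words $u$ with $\sigma_u\notin S(g)$ are the interior vertices of the domain tree in the reduced tree pair diagram of $g$. Thus $N(g)$ is the number of carets of that tree. It follows that $N(g)=N(g^{-1})$, that
\begin{equation}\label{eq-caret}
|S(g)\sd S(h)|=2N(gh^{-1}),
\end{equation}
and that $N$ is subadditive. Also $g\sigma_u$ is standard whenever $|u|\geq N(g)$.

\begin{thm}\label{thm-metric}
\begin{enumerate}
\item[(i)] {\rm \cite{bcst}} The word length on $T$ is bi-Lipschitz equivalent to $N$, and the inclusion of $F$ into $T$ is a quasi-isometric embedding.
\item[(ii)] {\rm \cite{birget}} The word length of $g\in V$ is at most a constant multiple of $N(g)\log(N(g)+1)$.
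\end{enumerate}
\end{thm}

For a subgroup $\Gamma$ of $V$ and a clopen set $U$, let $\Gamma_U$ be the group of elements of $\Gamma$ which are the identity on $U^c=\Ca\setminus U$. The stabilizer of $\sigma_v$ in $\Gamma$ is $\Gamma_{[v]^c}$. Conjugation by $\sigma_u$ gives isomorphisms $F\cong F_{[u]}$ and $V\cong V_{[u]}$.

Define $t\in F$ by
\[t(00z)=0z,\qquad t(01z)=10z,\qquad t(1z)=11z,\]
and let $t_u\in F_{[u]}$ be its conjugate by $\sigma_u$. For $r>0$ we have $t^r(0^{r+1}z)=0z$, so none of $\sigma_{0^j}$, $0\leq j\leq r$, lies in $S(t^r)$. Hence $N(t^r)\geq|r|$ for all $r\in\mathbb Z$.

An {\it arc} is a non-empty proper clopen subset of $\Ca$ which is an interval for the cyclic order. Cylinders other than $\Ca$ are arcs, and so are their complements. The group $T$ is transitive on arcs and on the points $u0^\infty$, and the stabilizer of $0^\infty$ in $T$ is $F$. In particular, each $T_{[v]^c}$ is conjugate to a subgroup of $F$.

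\begin{lem}\label{lem-orbit}
Let $\Gamma\in\{F,T,V\}$ and let $U$ be clopen. If a chart $w$ has a finite orbit under $\Gamma_{U^c}$, then $\im w\subseteq U$.
\end{lem}

\begin{proof}
Otherwise $\im w\setminus U$ contains a cylinder $[u]$. Then $t_u\in\Gamma_{U^c}$, and no non-zero power of $t_u$ fixes $w$.
\end{proof}

\begin{lem}\label{lem-random}
Let $\Lambda\in\{T,V\}$ act on a probability space $Y$, preserving the measure. If $y\mapsto K_y$ is an equivariant map into the closed subsets of $\Ca$, then $K_y$ is $\emptyset$ or $\Ca$ for a.e.\ $y$.
\end{lem}

\begin{proof}
The probability that $\emptyset\neq K_y\subseteq J$ is the same for all arcs $J$. It is zero, because there are infinitely many disjoint arcs. Every proper closed set is contained in one of the countably many arcs.
\end{proof}

\section{Finite sets of charts}\label{sec-finite}

The first lemma is the property of $T$ on which Theorem \ref{main-qi} rests.

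\begin{lem}\label{lem-cyclic}
Let $\mathcal Z$ be a non-empty finite set of charts. The elements of $T$ preserving $\mathcal Z$ induce at most $|\mathcal Z|$ permutations of $\mathcal Z$.
\end{lem}

\begin{proof}
These elements permute the points $w(0^\infty)$, $w\in\mathcal Z$, and preserve their cyclic order. So they induce at most $|\mathcal Z|$ permutations of these points. Suppose that $h\in T$ preserves $\mathcal Z$ and fixes all the points. Having a fixed point, $h$ preserves a linear order on $\Ca$, so all its periodic points are fixed. For $w\in\mathcal Z$, some positive power of $h$ fixes $w$ and is thus the identity on $\im w$. Therefore $hw=w$.
\end{proof}

For $g\in V$ and $M\geq0$, put $D(g)=\Sigma\sd S(g)$ and $\Sigma_M=\{\sigma_u:|u|\leq M\}$.

\begin{lem}\label{lem-spread}
Let $\rho,R\geq1$ and $M=\rho+2R$. If $g\Sigma_M\cap\Sigma_M=\emptyset$, then every cylinder of length $\rho$ meets the images of at least $R$ charts in $D(g)$.
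\end{lem}

\begin{proof}
Suppose that $|u|=\rho$ and that $[u]$ meets the images of fewer than $R$ charts in $D(g)$. Then there is $v=u0^j$ with $0\leq j<R$ and $\sigma_v\notin D(g)$. Thus $g\sigma_v=\sigma_{v'}$ for some word $v'$. Consider the $|v'|+1$ charts $g^{-1}\sigma_y$, where $y$ is a prefix of $v'$. They lie in $S(g)$ and their images contain $[v]$. At most $|v|+1$ of them are standard, and the others belong to $D(g)$. Hence $|v'|<|v|+R\leq M$, and $\sigma_{v'}\in g\Sigma_M\cap\Sigma_M$.
\end{proof}

Let $\cC$ be the set of all finite subsets of $\W$ whose images cover $\Ca$. The action of $V$ on $\cC$ has finite stabilizers, since only the identity fixes each chart of such a subset. For a finite set $\cS\subseteq\W$, let $E(\cS)$ be the union of its images, and put
\[\cS^+=\cS\cup\{\sigma_v:[v]\text{ is a maximal cylinder disjoint from }E(\cS)\}.\]
As $E(\cS)$ is clopen, $\cS^+$ belongs to $\cC$.

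\begin{lem}\label{lem-complete}
If $N(g)\leq\rho$ and both $E(\cS)$ and $E(g\cS)$ meet every cylinder of length $\rho$, then $(g\cS)^+=g\cS^+$.
\end{lem}

\begin{proof}
Let $[v]$ be a maximal cylinder disjoint from $E(\cS)$. Then $|v|>\rho$, so $v=ua$ with $a\in\{0,1\}$ and $|u|\geq\rho$. Consequently $g\sigma_u=\sigma_y$ for some $y$, and $g\sigma_v=\sigma_{ya}$. The set $E(g\cS)$ meets $[y]$ and misses $[ya]$, so $\sigma_{ya}\in(g\cS)^+$. This proves $g\cS^+\subseteq(g\cS)^+$. The same argument for $g^{-1}$ gives the other inclusion.
\end{proof}

\chapter{Canonical systems of charts and amenability}\label{ch-amenable}

Throughout this chapter, $\Gamma$ is a countable group, $\Lambda$ is a subgroup of $V$, and $(\Omega,m)$ is a coupling of $\Gamma$ and $\Lambda$. After preliminaries, we define the canonical system of a subgroup of $\Gamma$. We show that it is non-empty whenever the centralizer of the subgroup is non-amenable, and deduce Theorem \ref{main-product}.

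\section{Preliminaries on couplings}

Let $X$ be a fundamental domain for $\Lambda$. We normalize $\mu=m|_X$ to be a probability measure. For $\gamma\in\Gamma$ and $x\in X$, let $c(\gamma,x)$ be the element of $\Lambda$ such that $\gamma\cdot x=c(\gamma,x)\gamma x$ lies in $X$. This defines a $\mu$-preserving action of $\Gamma$ on $X$ and a cocycle:
\[c(\gamma\gamma',x)=c(\gamma,\gamma'\cdot x)c(\gamma',x).\]
A $\Lambda$-equivariant map $\varphi$ on $\Omega$ is determined by its restriction to $X$. It satisfies $\varphi(\gamma x)=\varphi(x)$ if and only if $\varphi(\gamma\cdot x)=c(\gamma,x)\varphi(x)$. In the same way, $\Lambda$ acts on $\Omega/\Gamma$ and preserves a finite measure there.

Every subgroup of $\Gamma$ has a measurable fundamental domain in $\Omega$. So the next lemma applies to its action on any invariant subset of $\Omega$, and on any extension of such a subset.

\begin{lem}\label{lem-reiter}
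Let a countable group $A$ act freely on a $\sigma$-finite measure space $\Omega'$, preserving the measure and with a measurable fundamental domain.
\begin{enumerate}
\item[(i)] If there are non-negative unit vectors $h_n\in L^1(\Omega')$ with $\|h_n\circ a-h_n\|_1\to0$ for all $a\in A$, then $A$ is amenable.
\item[(ii)] If there is an invariant non-negative unit vector in $L^1(\Omega')$, then $A$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y'$ be a fundamental domain. Sending $h$ to the function $a\mapsto\int_{aY'}h$ gives an equivariant contraction $L^1(\Omega')\to\ell^1(A)$, which takes non-negative unit vectors to probability measures.
\end{proof}

We shall produce such vectors as follows. Since the stabilizers for $\cC$ are finite, there is a $\Lambda$-equivariant map $\kappa$ from $\cC$ to the probability measures on $\Lambda$. Suppose that $\Omega'$ also carries a free measure-preserving action of $\Lambda$ which commutes with $A$ and has a fundamental domain $(X',\mu')$ of measure one. Given a $\Lambda$-equivariant map $\cT\colon\Omega'\to\cC$, put $h(\omega)=\kappa(\cT(\omega))(e)$. Then $h(\lambda x)=\kappa(\cT(x))(\lambda^{-1})$. Summing over $\lambda$, we get
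\begin{equation}\label{eq-h}
\|h\|_1=1,\qquad \|h\circ a-h\|_1\leq2\mu'(\{x\in X':\cT(ax)\neq\cT(x)\}).
\end{equation}

\section{The canonical system of a subgroup}

\begin{defn}
Let $B$ be a subgroup of $\Gamma$. A {\it $B$-system} is a $B$-invariant and $\Lambda$-equivariant map $\cS$ from $\Omega$ to the finite, possibly empty, subsets of $\W$.
\end{defn}

For each of the countably many $w\in\W$, take the essential supremum of the sets $\{\omega:w\in\cS(\omega)\}$ over all $B$-systems $\cS$. This gives a sequence $\cS_n$ of $B$-systems such that every $B$-system is a.e.\ contained in
\[\W_\omega(B)=\bigcup_n\cS_n(\omega).\]
The function $|\cS_n|$ is invariant under $B\times\Lambda$. By cutting $\cS_n$ along its level sets, we may assume that it is bounded for each $n$. We call $\W_\omega(B)$ the {\it canonical system} of $B$, and we put
\[\Fix_\omega(B)=\bigcup_{w\in\W_\omega(B)}\im w.\]
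This is an open subset of $\Ca$.

\begin{lem}\label{lem-canonical}
The following hold for a.e.\ $\omega$.
\begin{enumerate}
\item[(i)] $\Fix_{\lambda\omega}(B)=\lambda\Fix_\omega(B)$ and $\Fix_{\gamma\omega}(\gamma B\gamma^{-1})=\Fix_\omega(B)$ for $\lambda\in\Lambda$ and $\gamma\in\Gamma$.
\item[(ii)] If $B\subseteq B'$, then $\Fix_\omega(B')\subseteq\Fix_\omega(B)$.
\item[(iii)] If $z\in\Fix_\omega(B)$, then $\sigma_v\in\W_\omega(B)$ for every sufficiently long prefix $v$ of $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertions (i) and (ii) follow from maximality. If $\cS$ is a $B$-system and $y$ is a word, then $\omega\mapsto\{w\sigma_y:w\in\cS(\omega)\}$ is a $B$-system. So $\W_\omega(B)$ is closed under $w\mapsto w\sigma_y$. Write $z=w(z')$ with $w\in\W_\omega(B)$, and let $y$ run through the long prefixes of $z'$. The charts $w\sigma_y$ are then the standard charts of all long prefixes of $z$, which proves (iii).
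\end{proof}

\section{Amenability of centralizers}

\begin{thm}\label{thm-centralizer}
Let $A$ and $B$ be commuting subgroups of $\Gamma$. If $A$ is non-amenable, then $\Fix_\omega(B)\neq\emptyset$ for a.e.\ $\omega$.
\end{thm}

\begin{proof}
By Lemma \ref{lem-canonical} (i), the set where $\Fix_\omega(B)$ is empty is invariant under $A$, $B$ and $\Lambda$. Suppose that it has positive measure. We restrict $\Omega$ and $X$ to this set, renormalize $\mu$, and prove that $A$ is amenable.

\smallskip
{\it Step 1. For all $M$ and $\varepsilon>0$, there is $b\in B$ such that}
\begin{equation}\label{eq-mix}
\mu(\{x:c(b,x)\Sigma_M\cap\Sigma_M\neq\emptyset\})<\varepsilon.
\end{equation}
Let $B$ act unitarily on $L^2(X;\ell^2(\W))$ by $(b\eta)(b\cdot x)=c(b,x)\eta(x)$. If $\eta$ is invariant and $s>0$, then $x\mapsto\{w:|\eta(x)(w)|>s\}$ defines a $B$-system, which must be empty. So there is no non-zero invariant vector. Let $\eta_0$ be constantly equal to the indicator function of $\Sigma_M$. The vector of least norm in the closed convex hull of $B\eta_0$ is invariant, hence zero. The non-negative numbers
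\[\langle b\eta_0,\eta_0\rangle=\int_X|c(b,x)\Sigma_M\cap\Sigma_M|\,d\mu(x)\]
therefore have infimum zero. This proves Step 1.

\smallskip
{\it Step 2. A random finite set of charts.}
Fix a finite set $Q\subseteq A$ and $0<\varepsilon<1$. Choose $\rho\geq1$ such that
\[\mu(\{x:N(c(a,x))>\rho\})<\varepsilon\qquad(a\in Q).\]
Put $p=\varepsilon/\rho$, and choose $R$ with $2^\rho(1-p)^R<\varepsilon$. Only now choose $b\in B$ satisfying \eqref{eq-mix} for $M=\rho+2R$.

Let $\Xi$ be the space of subsets of $\W$, with the probability measure under which the charts are included independently with probability $p$. On $\Omega'=\Omega\times\Xi$, let $\Lambda$ act diagonally and let $A$ act on the first coordinate. The set $X'=X\times\Xi$ is a fundamental domain for $\Lambda$. The induced action of $A$ on it is $a\cdot(x,\xi)=(a\cdot x,c(a,x)\xi)$, and it preserves the product measure $\mu'$. Define
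\[\cS(x,\xi)=D(c(b,x))\cap\xi,\qquad \cT(x,\xi)=\cS(x,\xi)^+\]
on $X'$, and extend $\cT$ to a $\Lambda$-equivariant map $\Omega'\to\cC$. By Lemma \ref{lem-spread} and the choice of $R$,
\begin{equation}\label{eq-dense}
\mu'(\{E(\cS)\text{ misses some cylinder of length }\rho\})<2\varepsilon.
\end{equation}

\smallskip
{\it Step 3. Almost invariance.}
Let $a\in Q$, and write $g=c(a,x)$ and $g'=c(a,b\cdot x)$. As $a$ and $b$ commute, $c(b,a\cdot x)g=g'c(b,x)$. Hence
\[g^{-1}D(c(b,a\cdot x))=S(g)\sd S(g'c(b,x)).\]
Compare this set with $D(c(b,x))=\Sigma\sd S(c(b,x))$. By \eqref{eq-caret}, their symmetric difference has at most $2N(g)+2N(g')$ elements.

Since $b$ preserves $\mu$, we have $N(g),N(g')\leq\rho$ outside a set of measure $2\varepsilon$. For such $x$, the set $\xi$ meets the symmetric difference with probability at most $4\rho p=4\varepsilon$. When it does not, we have
\[\cS(a\cdot(x,\xi))=g\cS(x,\xi).\]
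Apply \eqref{eq-dense} at both $(x,\xi)$ and $a\cdot(x,\xi)$, and use Lemma \ref{lem-complete}. We obtain $\cT(a\cdot(x,\xi))=g\cT(x,\xi)$ outside a set of measure $10\varepsilon$.

By \eqref{eq-h}, there is a non-negative unit vector $h\in L^1(\Omega')$ with $\|h\circ a-h\|_1\leq20\varepsilon$ for all $a\in Q$. Integrating over $\Xi$ gives a vector in $L^1(\Omega)$ with the same properties. As $Q$ and $\varepsilon$ were arbitrary, Lemma \ref{lem-reiter} (i) shows that $A$ is amenable.
\end{proof}

\section{Indecomposability}

\begin{proof}[Proof of Theorem \ref{main-product}]
Let $\Lambda\in\{T,V\}$ and $\Gamma=A\times B$. Amenability is preserved by measure equivalence, so we may assume that $A$ is non-amenable. We show that $B$ is finite.

By Theorem \ref{thm-centralizer}, $\Fix_\omega(B)$ is a.e.\ non-empty. Since $B$ is normal in $\Gamma$, Lemma \ref{lem-canonical} (i) shows that it defines a $\Lambda$-equivariant map on $\Omega/\Gamma$. Lemma \ref{lem-random}, applied to the complement, gives $\Fix_\omega(B)=\Ca$ a.e.

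By compactness, there is $n$ such that the $B$-system $\cT=\cS_1\cup\cdots\cup\cS_n$ takes values in $\cC$ on a set of positive measure. This set is invariant under $B\times\Lambda$, and \eqref{eq-h} produces a $B$-invariant non-negative unit vector on it. Thus $B$ is finite by Lemma \ref{lem-reiter} (ii).
\end{proof}

\chapter{Classification in terms of measure equivalence}\label{ch-me}

In this chapter, $(\Omega,m)$ is a coupling of $\Gamma,\Lambda\in\{F,T,V\}$. Both groups lie in $V$, so Chapter \ref{ch-amenable} applies in both directions. For a subgroup $H$ of $\Lambda$, we write $\W'_\omega(H)$ and $\Fix'_\omega(H)$ for the objects obtained by exchanging the roles of $\Gamma$ and $\Lambda$. We first compare the two directions to obtain disjoint supports. We then examine how these supports can be arranged.

\section{Supports}

For a clopen set $U$, put
\[O_\omega(U)=\Fix_\omega(\Gamma_{U^c}),\qquad O'_\omega(U)=\Fix'_\omega(\Lambda_{U^c}).\]
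We think of $O_\omega(U)$ as the region of the second Cantor set which corresponds to $U$.

\begin{lem}\label{lem-two}
Let $B$ be a subgroup of $\Gamma$ and $v$ a word, and put $H=\Lambda_{[v]^c}$. Suppose that $\Omega_v=\{\omega:\sigma_v\in\W_\omega(B)\}$ has positive measure.
\begin{enumerate}
\item[(i)] If $H$ is amenable, then so is $B$.
\item[(ii)] For a.e.\ $\omega\in\Omega_v$, every chart in $\W'_\omega(H)$ has a finite $B$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\Omega_v$ is the union of the $B\times H$-invariant sets $E_n=\{\omega:\sigma_v\in\cS_n(\omega)\}$. Fix $n$ with $m(E_n)>0$. The union $Z$ of the sets $\lambda X\cap E_n$, over representatives $\lambda$ of the cosets $H\lambda$, is a fundamental domain for $H$ in $E_n$. Since $H$ is the stabilizer of $\sigma_v$,
\[m(Z)=\int_X|\cS_n(x)\cap\Lambda\sigma_v|\,d\mu(x)<\infty.\]
Thus $B$ acts on $Z\cong E_n/H$ preserving a finite measure, with a cocycle $\beta\colon B\times Z\to H$.

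For (i), take probability measures $\nu_j$ on $H$ which are asymptotically left-invariant. Define $h_j(\lambda z)=\nu_j(\lambda^{-1})/m(Z)$ for $\lambda\in H$ and $z\in Z$. For $b\in B$,
\[\|h_j\circ b-h_j\|_1=\frac1{m(Z)}\int_Z\|\beta(b,z)\nu_j-\nu_j\|_1\,dm(z)\longrightarrow0\]
by dominated convergence. Now apply Lemma \ref{lem-reiter} (i).

For (ii), let $\cS'$ be an $H$-system. It is $H$-invariant and $\Gamma$-equivariant, so it induces a $B$-equivariant map from $E_n/H$ to the countable set of finite subsets of $\W$. The image measure is finite and $B$-invariant, so its atoms have finite $B$-orbits. The same is then true of each chart belonging to one of these atoms.
\end{proof}

Combining (ii) with Lemma \ref{lem-orbit}, and then exchanging the two groups, we obtain the following for a.e.\ $\omega$, all clopen sets $U$ and all words $v$:
\begin{align}
\sigma_v\in\W_\omega(\Gamma_{U^c})&\ \Longrightarrow\ O'_\omega([v])\subseteq U,\label{eq-back}\\
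\sigma_v\in\W'_\omega(\Lambda_{U^c})&\ \Longrightarrow\ O_\omega([v])\subseteq U.\label{eq-forth}
\end{align}

\begin{thm}\label{thm-support}
Assume that $F$ is non-amenable. For a.e.\ $\omega$, the following hold for all non-empty clopen sets $U$ and $U'$.
\begin{enumerate}
\item[(i)] $O_{\lambda\omega}(U)=\lambda O_\omega(U)$ and $O_{\gamma\omega}(\gamma U)=O_\omega(U)$ for $\lambda\in\Lambda$ and $\gamma\in\Gamma$.
\item[(ii)] $O_\omega(U)$ is non-empty, and $U\subseteq U'$ implies $O_\omega(U)\subseteq O_\omega(U')$.
\item[(iii)] If $U$ and $U'$ are disjoint, then so are $O_\omega(U)$ and $O_\omega(U')$.
\item[(iv)] There is a cylinder $[u]$ with $O_\omega([u])\subseteq U$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (i) and the monotonicity in (ii) come from Lemma \ref{lem-canonical}. The group $\Gamma_U$ contains a copy of $F$ and commutes with $\Gamma_{U^c}$. So $O_\omega(U)\neq\emptyset$ by Theorem \ref{thm-centralizer}. In the same way, $O'_\omega(U)\neq\emptyset$.

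Suppose that $O_\omega(U)$ meets $O_\omega(U')$. By Lemma \ref{lem-canonical} (iii), some $\sigma_v$ lies in both $\W_\omega(\Gamma_{U^c})$ and $\W_\omega(\Gamma_{U'^c})$. By \eqref{eq-back}, $U\cap U'$ contains the non-empty set $O'_\omega([v])$. This proves (iii).

Finally, since $O'_\omega(U)\neq\emptyset$, some $\sigma_u$ lies in $\W'_\omega(\Lambda_{U^c})$. Then \eqref{eq-forth} gives (iv).
\end{proof}

The hypothesis of this theorem costs nothing for our purpose.

\begin{lem}\label{lem-F}
If two distinct groups among $F$, $T$ and $V$ are measure equivalent, then $F$ is non-amenable.
\end{lem}

\begin{proof}
This is clear if one of the two is $F$. Let $\Gamma=V$ and $\Lambda=T$. Apply Theorem \ref{thm-centralizer} to the non-amenable groups $A=V_{[0]}$ and $B=V_{[1]}$. By Lemma \ref{lem-canonical} (iii), the hypothesis of Lemma \ref{lem-two} holds for some $v$. Hence $T_{[v]^c}$ is non-amenable, and this group embeds in $F$.
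\end{proof}

\section{Classification}

\begin{proof}[Proof of Theorem \ref{main-me}]
Suppose that $\Gamma\neq\Lambda$. By Lemma \ref{lem-F}, we may use Theorem \ref{thm-support}.

\smallskip
{\it The case where $\Gamma=F$ and $\Lambda\in\{T,V\}$.}
The closed set
\[K_\omega=\bigcap_{j\geq1}\overline{O_\omega([0^j])}\]
is non-empty by compactness. It is disjoint from the non-empty open set $O_\omega([1])$. For $\gamma\in F$, the sets $\gamma^{-1}[0^j]$ form a neighborhood basis of $0^\infty$, as do the sets $[0^j]$. Hence $K_{\gamma\omega}=K_\omega$ by Theorem \ref{thm-support} (i) and (ii). So $K$ defines a $\Lambda$-equivariant map on $\Omega/\Gamma$, contrary to Lemma \ref{lem-random}.

\smallskip
{\it The case where $\Gamma=V$ and $\Lambda=T$.}
For non-empty clopen sets $U$ and $U'$, let $\Omega(U,U')$ be the set of $\omega$ for which some arc contains $O_\omega(U)$ and misses $O_\omega(U')$. This set is $T$-invariant, and $\gamma\Omega(U,U')=\Omega(\gamma U,\gamma U')$ for $\gamma\in V$. Thus
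\[q(U,U')=\mu(X\cap\Omega(U,U'))\]
satisfies $q(\gamma U,\gamma U')=q(U,U')$.

By Theorem \ref{thm-support} (iv), there are cylinders $U$ and $U'$ such that $O_\omega(U)\subseteq[0]$ and $O_\omega(U')\subseteq[1]$ on a set of positive measure. Then $q=q(U,U')$ is positive, and $U\cap U'=\emptyset$ by Theorem \ref{thm-support} (ii).

Partition each of $U$ and $U'$ into $k$ cylinders, and call the resulting cylinders $W_1,\ldots,W_{2k}$. For a $k$-element subset $I$ of $\{1,\ldots,2k\}$, put $W_I=\bigcup_{i\in I}W_i$. Every permutation of the $W_i$ is realized in $V$, so $q(W_I,W_{I^c})=q$ for all such $I$.

Now fix $x\in X$ and choose points $z_i\in O_x(W_i)$. They are distinct by Theorem \ref{thm-support} (iii). If $x\in\Omega(W_I,W_{I^c})$, then the $z_i$ with $i\in I$ are consecutive in the cyclic order on $z_1,\ldots,z_{2k}$. This happens for at most $2k$ sets $I$. Integrating over $X$, we get
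\[q\binom{2k}{k}\leq2k,\]
which is false for large $k$.
\end{proof}

\chapter{Classification in terms of quasi-isometry}\label{ch-qi}

In this chapter, we prove Theorem \ref{main-qi}. By Theorem \ref{thm-metric} (i), it suffices to treat the target $T$. We assume that $f\colon V\to T$ is a quasi-isometric embedding and look for a contradiction.

Here is an outline. We consider $k$ commuting cyclic subgroups of $V$, supported on disjoint cylinders. For each permutation of the cylinders, Section \ref{sec-paths} gives a path of length $O(k)$ in $V$ which visits them in the permuted order. In Section \ref{sec-supports}, we attach to each cyclic subgroup a small set of charts. These sets are nearly disjoint and do not depend on the permutation. We show that the image of the path passes close to a definite proportion of them. In Section \ref{sec-count}, Lemma \ref{lem-cyclic} shows that this is possible for too few permutations.

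\section{Geometric lemmas}\label{sec-paths}

For $a\in\{0,1\}$, put $\bar a=1-a$ and define $s_a,s'_a\in V$ by
\begin{gather*}
s_a(0az)=0z,\qquad s_a(0\bar az)=10z,\qquad s_a(1z)=11z,\\
s'_a(az)=0z,\qquad s'_a(\bar az)=1z.
\end{gather*}
Let $\tau$ be the copy of $t$ supported on the cylinder $[0]$. Fix a finite symmetric generating set of $V$ containing $\tau$ and all $s_a$, $s'_a$, and let $d$ be the word metric.

There is a finite set $\Phi\subseteq T$ containing $f(x)f(y)^{-1}$ whenever $d(x,y)\leq1$. Write $S_f(x)=S(f(x))$. By \eqref{eq-caret}, Theorem \ref{thm-metric} (i) and the subadditivity of $N$, there is $K\geq1$ such that
\begin{equation}\label{eq-qi}
\frac{N(xy^{-1})}{K}-K\leq|S_f(x)\sd S_f(y)|\leq Kd(x,y)\qquad(x,y\in V).
\end{equation}
In what follows, $\ell$ is a large integer and
\[k=2^\ell,\qquad R=\ell^2.\]
The constants implied by $O(\cdot)$ depend only on $f$ and the generating set.

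Let $u_1<\cdots<u_k$ be the words of length $\ell$. If $u_p=a_1\cdots a_\ell$, put
\[g_p=s_{a_\ell}\cdots s_{a_2}s'_{a_1}.\]
Then $g_p\sigma_{u_p}=\sigma_0$, so $g_pt_{u_p}g_p^{-1}=\tau$. For a permutation $\pi$ of $\{1,\ldots,k\}$, define $\hat\pi\in V$ by $\hat\pi\sigma_{u_i}=\sigma_{u_{\pi(i)}}$. For $m\in\mathbb Z^k$, put
\[x(\pi,m)=\hat\pi\prod_{i=1}^kt_{u_i}^{m_i},\qquad x_p(\pi,m)=g_px(\pi,m).\]
We denote by $e_1,\ldots,e_k$ the standard basis of $\mathbb Z^k$.

\begin{lem}\label{lem-paths}
\begin{enumerate}
\item[(i)] $d(x(\pi,m),x_p(\pi,m))\leq\ell$ and $\sum_{p<k}d(x_p(\pi,m),x_{p+1}(\pi,m))\leq4k$. The terms of this sum do not depend on $\pi$ or $m$.
\item[(ii)] $x_{\pi(i)}(\pi,m+e_i)=\tau x_{\pi(i)}(\pi,m)$. In particular,
\[d(x(\pi,m),x(\pi,m+re_i))\leq2\ell+|r|.\]
\item[(iii)] $d(x(\pi,m),x(\mathrm{id},m))=O(k\ell)$.
\item[(iv)] $N(x(\mathrm{id},m)x(\mathrm{id},m')^{-1})\geq\sum_i|m_i-m'_i|$.
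\end{enumerate}
\end{lem}

\begin{proof}
For (i), note that $d(x_p,x_{p+1})$ is the length of $g_{p+1}g_p^{-1}$. If the longest common prefix of $u_p$ and $u_{p+1}$ has length $j$, this length is at most $2(\ell-j)$. There are $2^j$ such $p$ for each $j<\ell$, and $\sum_{j<\ell}2^{j+1}(\ell-j)\leq4k$.

Assertion (ii) follows from $\hat\pi t_{u_i}\hat\pi^{-1}=t_{u_{\pi(i)}}$. Assertion (iii) follows from $N(\hat\pi)<k$ and Theorem \ref{thm-metric} (ii).

For (iv), observe that $\sigma_{u_iv}$ lies in $S(\prod_jt_{u_j}^{r_j})$ if and only if $\sigma_v$ lies in $S(t^{r_i})$. Now use $N(t^r)\geq|r|$.
\end{proof}

\section{Supports of commuting cyclic subgroups}\label{sec-supports}

Let $m$ and $m'$ be independent and uniformly distributed in $\{1,\ldots,R\}^k$. Let $\cF_i$ be the $\sigma$-algebra generated by $m'$ and $m_1,\ldots,m_i$. Define vectors in $\ell^2(\W)$ by
\[Z_\pi(m)=1_{S_f(x(\pi,m))}-1_\Sigma,\qquad Z=Z_{\mathrm{id}}.\]
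The squared distance between two such vectors is the cardinality appearing in \eqref{eq-qi}.

Let $\cL_i$ be the set of charts $w$ for which
\[Z(m_1,\ldots,m_{i-1},r,m'_{i+1},\ldots,m'_k)(w)\]
is not constant as $r$ runs through $\{1,\ldots,R\}$. By Lemma \ref{lem-paths} (ii), $|\cL_i|\leq KR(2\ell+1)=O(\ell^3)$.

A chart may belong to many of the sets $\cL_i$, so we discard its late occurrences. Let $\theta_w$ be the least $j$ such that $w$ lies in $\ell^2$ of the sets $\cL_1,\ldots,\cL_j$, with $\theta_w=\infty$ if there is no such $j$. Put
\[\cA_i=\{w\in\cL_i:i\leq\theta_w\}.\]
These are our supports. By construction they have the following properties.
\begin{enumerate}
\item[(A1)] $\cA_i$ is $\cF_{i-1}$-measurable and does not depend on $\pi$.
\item[(A2)] $|\cA_i|=O(\ell^3)$.
\item[(A3)] Each chart lies in at most $\ell^2$ of the sets $\cA_i$.
\end{enumerate}
Finally, put
\[J_i(\pi,m)=S_f(x_{\pi(i)}(\pi,m))\sd S_f(x_{\pi(i)}(\pi,m+e_i)).\]
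By Lemma \ref{lem-paths} (ii), $|J_i(\pi,m)|\leq K$. We say that $i$ is {\it visible} for $\pi$ if $J_i(\pi,m)$ meets $\cA_i$.

\begin{prop}\label{prop-visible}
There is $\delta>0$ such that, for all sufficiently large $\ell$ and every $\pi$, the expected number of indices visible for $\pi$ is at least $\delta k$.
\end{prop}

\begin{proof}
{\it Step 1. The vectors $Z$ and $Z_\pi$ are correlated.}
We have
\[\bE\|Z-\bE Z\|^2=\tfrac12\bE\|Z(m)-Z(m')\|^2,\qquad \bE|m_i-m'_i|=\frac{R^2-1}{3R}\geq\frac R4.\]
By \eqref{eq-qi} and Lemma \ref{lem-paths} (ii) and (iv),
\[\frac{kR}{8K}-\frac K2\leq\bE\|Z-\bE Z\|^2=O(kR).\]
By Lemma \ref{lem-paths} (iii), $\|Z_\pi-Z\|^2=O(k\ell)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-cov}
\bE\langle Z-\bE Z,Z_\pi\rangle\geq\frac{kR}{8K}-O(k\ell^{3/2}).
\end{equation}

\smallskip
{\it Step 2. The correlation is carried by the supports.}
Put $m^{(i)}=(m_1,\ldots,m_i,m'_{i+1},\ldots,m'_k)$, and define
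\[\Delta_i=Z(m^{(i)})-Z(m^{(i-1)}),\qquad Y_i=\bE[Z_\pi|\cF_i]-\bE[Z_\pi|\cF_{i-1}].\]
The vector $Y_i$ depends only on $m_1,\ldots,m_i$, and
\[\bE[\Delta_i|m]=\bE[Z|\cF_i]-\bE[Z|\cF_{i-1}].\]
By orthogonality of martingale differences, the left side of \eqref{eq-cov} equals $\sum_i\bE\langle\Delta_i,Y_i\rangle$.

The vector $\Delta_i$ is supported on $\cL_i$, and its entries lie in $\{0,\pm1\}$. By Lemma \ref{lem-paths} (ii), $\sum_i\|\Delta_i\|^2=O(kR)$.

For each chart $w$, the variable $\theta_w$ is a stopping time, and $Z_\pi(w)$ takes its values in an interval of length one. Hence
\[\bE\sum_{i>\theta_w}Y_i(w)^2=\bE\Bigl(\sum_{i>\theta_w}Y_i(w)\Bigr)^2\leq\bP(\theta_w<\infty).\]
At most $\ell^{-2}\sum_i|\cL_i|=O(k\ell)$ charts satisfy $\theta_w<\infty$. So the Cauchy--Schwarz inequality gives
\[\Bigl|\sum_i\bE\sum_{w\in\cL_i\setminus\cA_i}\Delta_i(w)Y_i(w)\Bigr|\leq O(kR)^{1/2}\,O(k\ell)^{1/2}=O(k\ell^{3/2}).\]
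Together with \eqref{eq-cov}, this yields
\begin{equation}\label{eq-main}
\sum_i\bE\sum_{w\in\cA_i}|Y_i(w)|\geq\frac{kR}{8K}-O(k\ell^{3/2}).
\end{equation}

\smallskip
{\it Step 3. Passage to single edges.}
Write $m^{i\to r}$ for the vector obtained from $m$ by replacing $m_i$ with $r$. If $r$ is uniform in $\{1,\ldots,R\}$ and independent of $(m,m')$, then
\[Y_i=\bE[Z_\pi(m)-Z_\pi(m^{i\to r})|\cF_i].\]
By (A1) and Jensen's inequality,
\[\bE\sum_{w\in\cA_i}|Y_i(w)|\leq\bE\bigl|\cA_i\cap\bigl(S_f(x(\pi,m))\sd S_f(x(\pi,m^{i\to r}))\bigr)\bigr|.\]
Replace $x$ by $x_{\pi(i)}$ in both terms. By Lemma \ref{lem-paths} (i), this changes the symmetric difference by at most $2K\ell$ charts. The new symmetric difference is contained in the union of the sets $J_i(\pi,m^{i\to j})$, $1\leq j\leq R$. The variable $m_i$ is uniform and independent of all the other coordinates, and $\cA_i$ does not depend on it. Therefore
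\begin{align*}
\bE\sum_{w\in\cA_i}|Y_i(w)|&\leq2K\ell+R\,\bE|\cA_i\cap J_i(\pi,m)|\\
&\leq2K\ell+RK\,\bP(i\text{ is visible for }\pi).
\end{align*}
Sum over $i$ and compare with \eqref{eq-main}. Since $R=\ell^2$, the proposition holds with $\delta=1/(16K^2)$.
\end{proof}

\section{The proof of Theorem \ref{main-qi}}\label{sec-count}

Average Proposition \ref{prop-visible} over $\pi$. We find values of $m$ and $m'$ for which the mean number of visible indices, over all permutations, is at least $\delta k$. Fix these values, so that the sets $\cA_i$ are fixed as well. Put $j=\lceil\delta k/2\rceil$, and let $\Pi$ be the set of permutations with at least $j$ visible indices. No permutation has more than $k$ visible indices, so
\begin{equation}\label{eq-lower}
|\Pi|\geq\delta k!/2.
\end{equation}

We now describe each $\pi\in\Pi$ by a short record. Choose a set $I$ of $j$ visible indices, and a chart $w_i\in\cA_i\cap J_i(\pi,m)$ for each $i\in I$. Put
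\[P=\pi(I),\qquad y_p=f(x_p(\pi,m)),\qquad h_p=y_py_1^{-1}.\]
For $p\in P$, let $v_p=y_pw_{\pi^{-1}(p)}$. If $p=\pi(i)$, then
\[J_i(\pi,m)=S(y_p)\sd S(\varphi y_p)=y_p^{-1}D(\varphi)\]
for some $\varphi\in\Phi$. So $v_p$ lies in the finite set $\bigcup_{\varphi\in\Phi}D(\varphi)$, which does not depend on $\ell$. By definition,
\begin{equation}\label{eq-record}
y_1w_{\pi^{-1}(p)}=h_p^{-1}v_p\qquad(p\in P).
\end{equation}

The {\it record} of $\pi$ consists of
\[I,\qquad P,\qquad (w_i)_{i\in I},\qquad (v_p)_{p\in P},\qquad (h_p)_{1\leq p\leq k}.\]
It does not include $y_1$. There are $e^{O(k)}$ choices for $I$, $P$ and $(v_p)$. By (A2), there are $e^{O(k\log\ell)}$ choices for $(w_i)$. By Lemma \ref{lem-paths} (i), each $h_{p+1}h_p^{-1}$ is a product of a prescribed number of elements of $\Phi$, and these numbers add up to at most $4k$. So there are at most $|\Phi|^{4k}$ choices for $(h_p)$. In total, there are at most $e^{O(k\log\ell)}$ records.

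Fix $\pi\in\Pi$, and let $\pi'\in\Pi$ have the same record. Let $y'_1=f(x_1(\pi',m))$. By \eqref{eq-record}, the element $h=(y'_1)^{-1}y_1$ of $T$ satisfies
\[hw_{\pi^{-1}(p)}=w_{\pi'^{-1}(p)}\qquad(p\in P).\]
In particular, $h$ preserves the set $\{w_i:i\in I\}$. By Lemma \ref{lem-cyclic}, there are at most $j$ possibilities for the function $p\mapsto w_{\pi'^{-1}(p)}$ on $P$. Given this function, (A3) leaves at most $\ell^2$ possibilities for each $\pi'^{-1}(p)$ with $p\in P$. There are $(k-j)!$ ways to extend $\pi'^{-1}$ outside $P$. Thus at most $j\ell^{2j}(k-j)!$ permutations share one record, and
\[|\Pi|\leq e^{O(k\log\ell)}(k-j)!.\]

Comparing this with \eqref{eq-lower}, we obtain
\[j!\leq\frac{k!}{(k-j)!}\leq e^{O(k\log\ell)}.\]
However, $j\geq\delta k/2$ and $k=2^\ell$, so $\log j!$ is at least a positive constant times $k\ell$ when $\ell$ is large. This is a contradiction, and Theorem \ref{main-qi} is proved. \qed

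\begin{rem}
The argument uses permutations of cylinders in the source group. It therefore gives no information when the source is $T$, and it does not compare $F$ with $T$.
\end{rem}

\backmatter
\begin{thebibliography}{99}

\bibitem{adams} S. Adams. Indecomposability of equivalence relations generated by word hyperbolic groups. {\it Topology} {\bf 33} (1994), 785--798.

\bibitem{bfs} U. Bader, A. Furman and R. Sauer. Weak notions of normality and vanishing up to rank in $L^2$-cohomology. {\it Int. Math. Res. Not.} (2014), 3177--3189.

\bibitem{birget} J.-C. Birget. The groups of Richard Thompson and complexity. {\it Internat. J. Algebra Comput.} {\bf 14} (2004), 569--626.

\bibitem{bck} A. Blum, S. Chawla and A. Kalai. Static optimality and dynamic search-optimality in lists and trees. {\it Algorithmica} {\bf 36} (2003), 249--260.

\bibitem{bip} R. Boutonnet, A. Ioana and J. Peterson. Properly proximal groups and their von Neumann algebras. {\it Ann. Sci. \'Ec. Norm. Sup\'er. (4)} {\bf 54} (2021), 445--482.

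\bibitem{brown} K. S. Brown. Finiteness properties of groups. {\it J. Pure Appl. Algebra} {\bf 44} (1987), 45--75.

\bibitem{bcst} J. Burillo, S. Cleary, M. Stein and J. Taback. Combinatorial and metric properties of Thompson's group $T$. {\it Trans. Amer. Math. Soc.} {\bf 361} (2009), 631--652.

\bibitem{cfp} J. W. Cannon, W. J. Floyd and W. R. Parry. Introductory notes on Richard Thompson's groups. {\it Enseign. Math. (2)} {\bf 42} (1996), 215--256.

\bibitem{es} B. Efron and C. Stein. The jackknife estimate of variance. {\it Ann. Statist.} {\bf 9} (1981), 586--596.

\bibitem{farley} D. S. Farley. Proper isometric actions of Thompson's groups on Hilbert space. {\it Int. Math. Res. Not.} (2003), 2409--2414.

\bibitem{furman} A. Furman. Gromov's measure equivalence and rigidity of higher rank lattices. {\it Ann. of Math. (2)} {\bf 150} (1999), 1059--1081.

\bibitem{gab} D. Gaboriau. Invariants $\ell^2$ de relations d'\'equivalence et de groupes. {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 95} (2002), 93--150.

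\bibitem{gs} G. Golan and M. Sapir. Divergence functions of Thompson groups. {\it Geom. Dedicata} {\bf 201} (2019), 227--242.

\bibitem{gromov} M. Gromov. Asymptotic invariants of infinite groups. In {\it Geometric group theory, Vol.\ 2}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{ho} U. Haagerup and K. K. Olesen. Non-inner amenability of the Thompson groups $T$ and $V$. {\it J. Funct. Anal.} {\bf 272} (2017), 4838--4852.

\bibitem{ipr} I. Ishan, J. Peterson and L. Ruth. Von Neumann equivalence and properly proximal groups. {\it Adv. Math.} {\bf 438} (2024).

\bibitem{jol} P. Jolissaint. Moyennabilit\'e int\'erieure du groupe $F$ de Thompson. {\it C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 325} (1997), 61--64.

\bibitem{kida1} Y. Kida. The mapping class group from the viewpoint of measure equivalence theory. {\it Mem. Amer. Math. Soc.} {\bf 196} (2008), no.\ 916.

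\bibitem{kida2} Y. Kida. Measure equivalence rigidity of the mapping class group. {\it Ann. of Math. (2)} {\bf 171} (2010), 1851--1901.

\bibitem{ms} N. Monod and Y. Shalom. Orbit equivalence rigidity and bounded cohomology. {\it Ann. of Math. (2)} {\bf 164} (2006), 825--878.

\bibitem{ow} D. S. Ornstein and B. Weiss. Ergodic theory of amenable group actions. I. The Rohlin lemma. {\it Bull. Amer. Math. Soc. (N.S.)} {\bf 2} (1980), 161--164.

\bibitem{popa} S. Popa. On the superrigidity of malleable actions with spectral gap. {\it J. Amer. Math. Soc.} {\bf 21} (2008), 981--1000.

\bibitem{rubin} M. Rubin. On the reconstruction of topological spaces from their groups of homeomorphisms. {\it Trans. Amer. Math. Soc.} {\bf 312} (1989), 487--538.

\bibitem{st} R. Sauer and W. Thumann. $L^2$-invisibility and a class of local similarity groups. {\it Compos. Math.} {\bf 150} (2014), 1742--1754.

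\bibitem{wilber} R. Wilber. Lower bounds for accessing binary search trees with rotations. {\it SIAM J. Comput.} {\bf 18} (1989), 56--67.

\bibitem{zimmer} R. J. Zimmer. Ergodic actions of semisimple groups and product relations. {\it Ann. of Math. (2)} {\bf 118} (1983), 9--19.

\end{thebibliography}
\end{document}
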